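\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\V{{\mathbb V}}
\def\A{{\mathcal A}}
\def\L{{\mathcal L}}
\def\m{{\mathfrak m}}
\def\p{{\mathfrak p}}
\def\bi{{\mathbf i}}
\def\bj{{\mathbf j}}
\def\ch{\operatorname{ch}}
\def\Ind{\operatorname{Ind}}
\def\Res{\operatorname{Res}}
\def\pro{\operatorname{pr}}
\def\sh{\operatorname{sh}}
\def\NC{\mathit{NC}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\title{The grove algebra has a canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a basis of the coordinate ring of the space of planar electrical networks that is positive, is permuted by rotation, and is compatible with every stratum of the uncrossing order. This proves two conjectures of Gao, Lam and Xu, and shows that electroid varieties are projectively normal and arithmetically Cohen--Macaulay.
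\end{abstract}

\maketitle

\section{The Theorem}

Write $P_n$ for the uncrossing poset \cite{Lam15}. Its elements are the matchings of $2n$ points on a circle, one moves down by resolving crossings, and the rank $c(\tau)$ counts crossings. Its minimal elements form the set $\NC_n$ of noncrossing matchings.

A planar electrical network $\Gamma$, or more generally a cactus network \cite{Lam18}, is encoded by a medial graph with $2n$ endpoints and one crossing for each edge of $\Gamma$. For an edge of conductance $t$, give weight $t$ to the resolution that contracts it and weight $1$ to the resolution that deletes it. The {\it grove coordinate} $L_\sigma(\Gamma)$ is the total weight of the ways to resolve all crossings so as to obtain $\sigma\in\NC_n$ and no closed loop. The vectors $\L(\Gamma)=\sum_\sigma L_\sigma(\Gamma)\,\sigma$, up to scale, form a compact space $E_n=\bigsqcup_{\tau\in P_n}E_\tau$. By \cite{Lam18}, the cell $E_\tau$ is parametrized by $c(\tau)$ positive conductances, its closure is $\bigsqcup_{\eta\le\tau}E_\eta$, and $L_\sigma$ is positive on it if $\sigma\le\tau$ and zero otherwise.

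The {\it electroid variety} $X_\tau$ is the complex Zariski closure of $E_\tau$. It is irreducible of dimension $c(\tau)$. (We check at the end that it agrees with the variety defined in \cite{Lam18}.) The {\it grove algebra} $G_n=\bigoplus_d G_{d,n}$ is the homogeneous coordinate ring of the largest $X_\tau$. Let $\rho$ be the rotation $i\mapsto i+1$ of the $2n$ points.

For $i\le j\le i+2n$, let $h_\tau(i,j)$ be the number of strands of $\tau$ with exactly one end in $\{i+1,\ldots,j\}$ modulo $2n$. The embedding of $P_n$ in the dual of affine Bruhat order \cite{Lam18}, together with \cite[Theorem 8.3.7]{BB}, gives
\begin{equation}\label{eq:order}
\eta\le\tau\quad\Longleftrightarrow\quad h_\eta(i,j)\le h_\tau(i,j)\ \text{ for all } i,j.
\end{equation}
We identify $\sigma\in\NC_n$ with the Dyck path $h_\sigma(0,\cdot)$. A {\it $d$-fan} is a family of $d$ nested Dyck paths of length $2n$. We write it as $\pi=(\lambda^0,\ldots,\lambda^{2n})$, where $\lambda^j=(\lambda^j_1\ge\cdots\ge\lambda^j_d)$ lists the heights at $j$. {\it Promotion} \cite{PPSS,HKP} is the bijection on $d$-fans given by $\pro\pi=(\mu^0,\ldots,\mu^{2n})$, where $\mu^0=\mu^{2n}=0$ and
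\begin{equation}\label{eq:local}
\mu^j=\operatorname{dom}(\mu^{j-1}+\lambda^{j+1}-\lambda^j)\qquad(0<j<2n).
\end{equation}
Here $\operatorname{dom}$ takes absolute values and sorts them in decreasing order.

\begin{theorem}\label{thm:main}
For all $d,n\ge1$ there is a basis $\{C_\pi\}$ of $G_{d,n}$ indexed by $d$-fans, and a map $\pi\mapsto\tau(\pi)\in P_n$, with the following properties.
\begin{enumerate}
\item In degree one, $C_\sigma=L_\sigma$.
\item For every cactus network $\Gamma$, the value $C_\pi(\Gamma)$ is a polynomial in the conductances with nonnegative integer coefficients.
\item Every product $C_\pi C_{\pi'}$ is a nonnegative integer combination of basis elements.
\item $C_\pi\circ\rho=C_{\pro\pi}$.
\item $C_\pi$ is strictly positive on $E_\tau$ if $\tau(\pi)\le\tau$, and vanishes on $E_\tau$ otherwise. The $C_\pi$ with $\tau(\pi)\le\tau$ form a basis of $\C[X_\tau]_d$.
\end{enumerate}
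\end{theorem}

The matching $\tau(\pi)$ is explicit: $h_{\tau(\pi)}(i,i+j)$ is the height at $j$ of the top path of $\pro^i\pi$.

\begin{theorem}\label{thm:geom}
The ideal of $X_\tau$ in $G_n$ is generated by the $L_\sigma$ with $\sigma\not\le\tau$. The homogeneous coordinate ring $\C[X_\tau]$ is normal and Cohen--Macaulay.
\end{theorem}

For $n=3$, a triangle with conductances $a,b,c$ has grove coordinates
$$
\alpha_1=1,\qquad(\beta_1,\beta_2,\beta_3)=(a,b,c),\qquad\alpha_2=ab+bc+ca,
$$
and the only relation is $\alpha_1\alpha_2=\beta_1\beta_2+\beta_2\beta_3+\beta_3\beta_1$. Here (1)--(4) force the basis to consist of the monomials not divisible by $\alpha_1\alpha_2$.

The poset $P_n$ with a minimum adjoined is Eulerian \cite{Lam15} and shellable \cite{HK}, and in both respects it resembles Bruhat order. For the Grassmannian, Lusztig's dual canonical basis ties the Bruhat combinatorics to total positivity, cyclic symmetry and the ideals of positroid varieties \cite{Lam19}. Gao, Lam and Xu \cite[Conjectures 1.4 and 1.5]{GLX} predicted an {\it electrical canonical basis} that does the same for networks. Theorem \ref{thm:main} proves both conjectures. Part (3) is stronger than they asked, since their conjecture concerns only monomials in the $L_\sigma$. The largest electroid variety is a Lagrangian Grassmannian \cite{BGKT,CGS}, but $E_n$ is not Lusztig's nonnegative part of it, so the usual theory for the symplectic group does not apply.

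A basis for $d=2$, the Bush basis, was constructed in \cite{GLX}. Hopkins, Kim and Pfannerer \cite{HKP} related it to promotion, and explained what a basis in all degrees would imply for cyclic sieving. We do not claim that our basis coincides with the Bush basis when $d=2$. We understand that Shen, Smith and Speyer have studied reducedness, irreducibility, regularity in codimension one and Frobenius splitting for electroid varieties. We have not consulted that work, and claim no priority for those properties.

Our basis comes from the enveloping algebra of the electrical Lie algebra of Lam and Pylyavskyy \cite{LP}, through the simple modules of the affine VW supercategory of \cite{BDE1}. The link between this category and Temperley--Lieb relations goes back to \cite{BDE2}. Nehme and Stroppel \cite{NS} used a graded version of it to categorify a quantum electrical algebra, so the idea that it gives a positive multiplication is theirs. The key additional fact here is that the {\it co}multiplication is positive too (Lemma \ref{lem:product}). Cyclic symmetry is then deduced from positivity.

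\section{Medial graphs with dots}

We work over an algebraically closed field $K\supseteq\C$. A field other than $\C$ is needed only for the proof of Lemma \ref{lem:product}.

A {\it word} is a sequence $\bi=(i_1,\ldots,i_k)$ in $K$, and its {\it content} is the underlying multiset. The {\it character} of a finite-dimensional $K[y_1,\ldots,y_k]$-module assigns to $\bi$ the dimension of the generalized eigenspace with eigenvalues $\bi$. The {\it words of} the module are those on which its character is nonzero. Put $e_\bi=e_{i_k}\cdots e_{i_1}$, so that functions on words are linear forms on a free algebra. We multiply such functions by the shuffle product, which is dual to the coproduct $\Delta e_i=e_i\otimes1+1\otimes e_i$.

A {\it multisegment} $\m=\sum_r[a_r,b_r]$ is a finite multiset of nonempty intervals of $\Z$. Its content is their multiset union. Let $|\m|$ be the sum of their sizes and $\|\m\|$ the sum of the squares of their sizes. Write $\m\prec\m'$ if $(|\m|,\|\m\|)$ is lexicographically smaller than $(|\m'|,\|\m'\|)$. A {\it ladder} is a possibly empty multisegment with $a_1<\cdots<a_N$ and $b_1<\cdots<b_N$. For a ladder put
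$$
e_\m=(e_{b_1}e_{b_1-1}\cdots e_{a_1})\cdots(e_{b_N}e_{b_N-1}\cdots e_{a_N}).
$$

Let $H_m$ be the degenerate affine Hecke algebra, generated by the symmetric group and $K[y_1,\ldots,y_m]$, with $y_{r+1}=s_ry_rs_r+s_r$. We use the following standard facts about its finite-dimensional modules \cite{Kle,Ram,Suz,Zel}.
\begin{enumerate}
\item[(H1)] The simple characters are linearly independent. Induction multiplies characters. Inducing two simple modules, with eigenvalues in two different cosets of $\Z$, gives a simple module.
\item[(H2)] The simple modules $S_\m$ with integer eigenvalues are indexed by multisegments with $|\m|=m$. The shuffle product of the words $(a_r,a_r+1,\ldots,b_r)$ is $\ch S_\m$ plus a sum of characters $\ch S_{\m'}$ with $\m'\succ\m$.
\item[(H3)] If $\m$ is a ladder, $\ch S_\m$ is $1$ on the monomials obtained from $e_\m$ by commuting letters $e_i,e_j$ with $|i-j|>1$, and $0$ on all others.
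\end{enumerate}

The first lemma is a form of a result of Gurevich \cite{Gur}.

\begin{lemma}\label{lem:width}
If no word of $S_\m$ has $d+1$ consecutive equal letters, then $\m$ is a sum of $d$ ladders.
\end{lemma}
\begin{proof}
The converse holds, because $S_{\m_1+\cdots+\m_d}$ occurs in the module induced from the $S_{\m_k}$, and no word of a ladder has two consecutive equal letters. Let $\mathfrak n$ be the Lie algebra of strictly lower triangular matrices, with $e_i=E_{i+1,i}$ and basis $x_{[a,b]}=E_{b+1,a}$. By (H2), the $\ch S_\m$ are linear forms on $U(\mathfrak n)$. Those satisfying the hypothesis vanish on the two-sided ideal $I$ generated by the $e_i^{d+1}$. By (H1) and a dimension count in each content, it suffices to show that $U(\mathfrak n)/I$ is spanned by the PBW monomials indexed by sums of $d$ ladders.

By Dilworth's theorem, any other multisegment contains a chain $[a_0,b_0]\supseteq\cdots\supseteq[a_d,b_d]$. Choose $i\in[a_d,b_d]$. The $x_{[a,b]}$ with $a\le i\le b$ commute. Conjugating $e_i^{d+1}$ by unitriangular matrices shows that $I$ contains $(\sum_{a\le i\le b}u_av_bx_{[a,b]})^{d+1}$ whenever $u_i=v_i=1$. Extracting a coefficient gives $\sum_{w}\prod_kx_{[a_k,b_{w(k)}]}\in I$, summed over permutations $w$ of $\{0,\ldots,d\}$. The nested monomial is the unique one in this sum with largest $\|\cdot\|$. Now induct on the number of segments, and then on $\|\cdot\|$.
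\end{proof}

Let $\A$ be the affine VW supercategory \cite{BDE1}. It is monoidal, with objects $0,1,2,\ldots$. The space $\A(k,l)$ of morphisms $k\to l$ is spanned by medial graphs with $k$ endpoints at the bottom and $l$ at the top, whose strands may carry dots. The generators are an even crossing $s$, an even dot $y$, an odd cap $\cap$ and an odd cup $\cup$. The crossings satisfy the relations of the symmetric group. An undotted diagram is zero if it has a closed strand. Otherwise it equals, up to sign, a fixed lensless diagram for its matching, with all cups above all caps. Dots move by the rules
\begin{equation}\label{eq:dots}
\begin{aligned}
y_2s&=sy_1+1+{\cup}{\cap},&\qquad sy_2&=y_1s+1-{\cup}{\cap},\\
{\cap}(y_2-y_1)&={\cap},&(y_2-y_1){\cup}&=-{\cup}.
\end{aligned}
\end{equation}
For $z\in K$, the substitution $y\mapsto y+z$ is an automorphism of $\A$.

The space $\A(k,l)$ is a module over the polynomial ring with one variable $y_p$ for each of the $k+l$ endpoints. By \cite[Theorem 2]{BDE1}, the undotted lensless diagrams generate it. Let $F_c$ be the submodule generated by those with at most $c$ crossings. If $D$ is one with $c$ crossings and $p,p'$ are the ends of a strand, then sliding a dot along that strand gives
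\begin{equation}\label{eq:slide}
(y_p-y_{p'}-\kappa)D\in F_{c-1},
\end{equation}
since each error term is an undotted diagram obtained by resolving a crossing of $D$. Here $\kappa=0$ for a through strand, and $\kappa=\pm1$ for a cup or a cap.

A {\it module} $M=(M_k)$ is a linear functor from $\A$ to finite-dimensional vector spaces, with parity ignored. Its character $\ch M=\sum_k\ch M_k$ is a function on all words. We use the usual facts about idempotent truncation. If $L$ is simple and $L_k\ne0$, then $L_k$ is a simple $\A(k,k)$-module that determines $L$. Composition multiplicities are finite, and $\ch M=\sum_L[M:L]\ch L$, the sum being finite in each degree. The {\it bottom} of a simple module $L$ is the first nonzero $L_m$. Diagrams with a cap kill it, so it is a simple $H_m$-module.

Placing diagrams side by side makes $\Res M=(M_{a+b})_{a,b}$ a module over the ordinary tensor product $\A\otimes\A$. To make the two actions commute, multiply the odd morphisms of the second factor by $(-1)^{\lfloor a/2\rfloor}$. The composition factors of $\Res M$ are outer products $L\boxtimes L'$ of simple modules.

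\begin{lemma}\label{lem:content}
The content of any word of a simple module $L$ is the content of a word of its bottom, together with some pairs $\{i,i+1\}$.
\end{lemma}
\begin{proof}
Let $L_m$ be the bottom, and filter $L_k=\A(m,k)L_m$ by the spaces $F_cL_m$. Over $K[y_1,\ldots,y_k]$, the $c$-th subquotient is generated by vectors $Dv$, where $v$ is a generalized eigenvector and $D$ has $c$ crossings and no cap. Apply \eqref{eq:slide} to each strand of $D$.
\end{proof}

Let $\V$ have basis $v_a$, $a\in K$, and put $e_iv_a=\delta_{ia}(v_{a+1}+v_{a-1})$. The $e_i$ act on tensor and exterior powers of $\V$ by the Leibniz rule.

\begin{lemma}\label{lem:exist}
Let $u,u'$ both be of the form $v_{a_1}\otimes\cdots\otimes v_{a_N}$, or both of the form $v_{a_1}\wedge\cdots\wedge v_{a_N}$ with integers $a_1>\cdots>a_N$. The coefficient of $u'$ in $e_\bi u$, as a function of $\bi$, is the character of a module.
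\end{lemma}
\begin{proof}
The computation follows that for Kac modules in \cite{BDE2}. Let $\p=\p_{-1}\oplus\mathfrak{gl}_N\oplus\p_1$ be the periplectic Lie superalgebra. Its vector representation is $V=V_0\oplus V_1$, with basis indexed by $1,\ldots,N,1',\ldots,N'$, and $V_1\cong V_0^*$ over $\mathfrak{gl}_N$. Put
$$
A^\pm_{rs}=E_{rs}\pm E_{s'r'},\qquad Y_{rs}=E_{r's}-E_{s'r},\qquad Z_{rs}=E_{sr'}-E_{rs'}.
$$
The $A^-_{rs}$ span $\mathfrak{gl}_N$ and the $Y_{rs}$ span $\p_{-1}$. By \cite{BDE1}, for any $\p$-module $M$ the category $\A$ acts on the spaces $M\otimes V^{\otimes k}$ by $\p$-homomorphisms. The dot $y_k$ acts on $(M\otimes V^{\otimes k-1})\otimes V$ by
$$
\Omega=\sum_{r,s}A^-_{rs}\otimes A^+_{sr}+\sum_{r<s}Y_{rs}\otimes Z_{rs}+\Omega_1,\qquad \Omega_1\in\p_1\otimes\operatorname{End}V.
$$

Let $M_u$ be the $\mathfrak{gl}_N$-module of highest weight $\nu=(a_r+r-1)_r$ that is a Verma module in the tensor case and is finite-dimensional and simple in the wedge case. Write $\Ind$ for induction from $\mathfrak{gl}_N\oplus\p_1$ to $\p$, with $\p_1$ acting by zero. Then $(\Ind M_u)\otimes V$ has the submodule $\Ind(M_u\otimes V_0)$, with quotient $\Ind(M_u\otimes V_1)$.

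On $M_u\otimes V_0$, the operator $\Omega$ is the Casimir tensor of $\mathfrak{gl}_N$. So it preserves the submodule, and acts by $a_r$ on the section of highest weight $\nu+\epsilon_r$. In the quotient, for $x\in M_u$ and $v\in V_1$, we have $Y_{rs}x\otimes Z_{rs}v=-x\otimes Y_{rs}Z_{rs}v$. Also $\sum_{r<s}Y_{rs}Z_{rs}=N-1$ and $A^+_{sr}=-A^-_{sr}$ on $V_1$. The Casimir tensor has eigenvalue $-(a_r+N-1)$ on the section of highest weight $\nu-\epsilon_r$, so $\Omega$ acts there by $a_r$ as well.

Iterating, the generalized $\bi$-eigenspace in $(\Ind M_u)\otimes V^{\otimes k}$ is filtered by modules $\Ind M_{u'}$, with multiplicities given by $e_\bi u$. Take coinvariants for $\p_{-1}$ and then for the strictly lower triangular subalgebra of $\mathfrak{gl}_N$. This is exact on modules with such a filtration, and leaves only the highest weight line of each $\Ind M_{u'}$. The weight space corresponding to $u'$ is the required $\A$-module.
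\end{proof}

For $\m=\sum_r[a_r,b_r]$, let $\psi_\m$ be the character given by $u=\bigotimes_r v_{a_r}$ and $u'=\bigotimes_r v_{b_r+1}$. It is supported on integer words, vanishes below degree $|\m|$, and in that degree is the shuffle product in (H2). Hence $S_\m$ is the bottom of a simple module $L(\m)$ with integer words. These are all the simple modules with integer words. Writing $\chi_\m=\ch L(\m)$, we have
\begin{equation}\label{eq:psi}
\psi_\m\in\chi_\m+\sum_{\m'\succ\m}\N\chi_{\m'}.
\end{equation}
Such sums may be infinite, but by Lemma \ref{lem:content} only finitely many $\chi_\m$ are nonzero on a given word. Taking $a_r=b_r\in K$ arbitrary gives the character of any principal series module in the lowest degree. So every finite-dimensional simple $H_m$-module is the bottom of a simple $\A$-module.

\begin{lemma}\label{lem:product}
We have $\chi_\m\chi_{\m'}\in\chi_{\m+\m'}+\sum_{\m''\succ\m+\m'}\N\chi_{\m''}$.
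\end{lemma}
\begin{proof}
By (H2), applied in the lowest degree, it suffices to show that $\chi_\m\chi_{\m'}$ is the character of a module. Let $K$ be the field of complex Puiseux series in $z$. Simple modules remain simple over $K$, by Burnside's theorem. A superscript $z$ will denote the twist that adds $z$ to all eigenvalues. By (H1), there is a simple module $Q$ whose bottom is induced from $S_\m\boxtimes S_{\m'}^z$. We claim that
\begin{equation}\label{eq:generic}
\ch Q=\chi_\m\,\chi_{\m'}^z.
\end{equation}

First, $\ch Q$ is unchanged when adjacent letters $i,j$ with $i-j\notin\Z$ are exchanged. Indeed, let $t=y_{r+1}-y_r$ at the two positions concerned. By \eqref{eq:dots}, the cap at these positions kills both generalized eigenspaces. The same relations show that $\varphi=s_rt-1$ maps each of them to the other, and that $\varphi^2=1-t^2$ on them. This is invertible.

It is therefore enough to check \eqref{eq:generic} on {\it sorted} words $\bi\bj$, where $\bi$ consists of integers and $\bj$ of non-integers. Let $Q_{a,b}\subseteq Q_{a+b}$ be the sum of their generalized eigenspaces with $|\bi|=a$ and $|\bj|=b$. Consider the map
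$$
\A(a+b,a'+b')\longrightarrow\operatorname{Hom}(Q_{a,b},Q_{a',b'})
$$
given by acting and then projecting. It is linear over the variables $y_p$. Call an endpoint {\it left} if it is among the first $a$ at the bottom or the first $a'$ at the top, and {\it right} otherwise. A diagram with no strand from left to right lies in the submodule $\A(a,a')\otimes\A(b,b')$. By \eqref{eq:slide}, some product $\Phi$ of forms $y_p-y_{p'}-\kappa$, with $p$ left, $p'$ right and $\kappa\in\Z$, carries all of $\A(a+b,a'+b')$ into this submodule. But $\Phi$ acts invertibly on the finite-dimensional target. So the submodule has the same image as the whole space.

Since $Q$ is simple, it follows that a submodule of $\Res Q$ meeting one $Q_{a,b}$ nontrivially contains all of them. Thus a single composition factor $L\boxtimes L'$ of $\Res Q$ accounts for all these spaces, and
$$
(\ch Q)(\bi\bj)=(\ch L)(\bi)\,(\ch L')(\bj)
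$$
for sorted words. By Lemma \ref{lem:content}, the bottom of $L$ has only integer eigenvalues and that of $L'$ has none. Comparing the shortest sorted words and using (H1), these bottoms are $S_\m$ and $S_{\m'}^z$. This proves \eqref{eq:generic}.

Finally we specialize $z$ to $0$. Let $O\subset K$ be the valuation ring, and let $\A_O$ be the $O$-span of the diagrams. Choose $0\ne v\in Q_m$ for some $m$, and put $Q^O_k=\A_O(m,k)v$. All eigenvalues of the dots lie in $O$, so the dots act on $Q_m$ and $Q_k$ by operators integral over $O$. Since finitely many diagrams generate $\A_O(m,k)$ over the dots, $Q^O_k$ is finitely generated over $O$, hence free. It spans $Q_k$, because $Q$ is simple. Its reduction modulo the maximal ideal is a complex module with character $\chi_\m\chi_{\m'}$.
\end{proof}

\section{The electrical Lie algebra}

Let $U$ be the complex algebra with generators $e_i$, $i\in\Z$, and the relations of \cite{LP}:
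$$
[e_i,e_j]=0\quad(|i-j|>1),\qquad[e_i,[e_i,e_{i\pm1}]]=-2e_i.
$$
It is an enveloping algebra, with coproduct $\Delta$. Put $e_i^{(k)}=e_i^k/k!$, and let $\sh$ be the automorphism $e_i\mapsto e_{i+1}$.

\begin{theorem}\label{thm:U}
The $\chi_\m$ descend to $U$, and are the coordinate functions of a basis $\{b_\m\}$. Both the product and the coproduct have nonnegative integer structure constants in this basis. The basis is permuted by $\sh$, we have $b_{k[i,i]}=e_i^{(k)}$, and $b_\m$ is a polynomial in the $e_i$ with $i$ in the content of $\m$.
\end{theorem}
\begin{proof}
On $\V$ we have $e_i^2=0$, $e_ie_{i\pm1}e_i=e_i$, and $e_ie_j=0$ for $|i-j|>1$. So $\V$ is a $U$-module, and the $\psi_\m$ descend to $U$. Let $x$ be in the ideal of relations. If $\m$ were maximal with $\chi_\m(x)\ne0$, then \eqref{eq:psi} would give $\psi_\m(x)\ne0$. So the $\chi_\m$ descend too.

Let $U_{\le\nu}$ be the span of the monomials whose content is contained in a multiset $\nu$. The leading terms of the relations are the Serre relations for $\mathfrak n$, so $\dim U_{\le\nu}$ is at most the number of $\m$ with content contained in $\nu$. The corresponding $\chi_\m$ are independent on $U_{\le\nu}$ by (H1), and the others vanish there by Lemma \ref{lem:content}. This gives the basis and the last assertion.

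Positivity of the coproduct is Lemma \ref{lem:product}. The coefficient of $b_\m$ in $b_{\m''}b_{\m'}$ is the multiplicity of $L(\m')\boxtimes L(\m'')$ in $\Res L(\m)$. The automorphism $y\mapsto y+1$ gives invariance under $\sh$. Finally, by Lemma \ref{lem:content} the word $(i,\ldots,i)$ of length $k$ occurs only in $L(k[i,i])$, and by (H2) it occurs there $k!$ times.
\end{proof}

The quotient $T=U/(e_i^2:i\in\Z)$ is the Temperley--Lieb algebra in which closed loops are zero. It has a basis of noncrossing diagrams, and a product $gh$ stacks $g$ on top of $h$. By Jones' normal form \cite{Jon}, these diagrams are the images $w_\m$ of the monomials $e_\m$, one for each ladder. Let $p:U\to T$ be the projection.

\begin{lemma}\label{lem:separate}
For distinct diagrams $w,w'$ there are diagrams $g,h$ with $gwh=0$ and $gw'h\ne0$.
\end{lemma}
\begin{proof}
We may assume that $w$ and $w'$ are vertical outside $[1,n]$. Let the cups and the caps of $h$ both be the fully nested matching of $[1,2n]$. Then $wh$ and $w'h$ are nonzero, and their cups form distinct matchings $\sigma,\sigma'\in\NC_n$. Take a shortest arc $(i,j)$ of $\sigma$ that is not in $\sigma'$. The arcs inside it belong to both. Some noncrossing matching of $[i,j]$ closes the restriction of $\sigma$ into a single loop (delete a short arc and induct). Use it for the caps and cups of $g$. With the inner arcs it forms a single path from $i$ to $j$, which closes up in $\sigma$ but not in $\sigma'$.
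\end{proof}

\begin{lemma}\label{lem:TL}
If $\m$ is a ladder then $p(b_\m)=w_\m$. Otherwise $p(b_\m)=0$.
\end{lemma}
\begin{proof}
For a ladder $\m$, apply Lemma \ref{lem:exist} to the wedge of the $v_{a_r}$ and the wedge of the $v_{b_r+1}$. By (H3), the resulting character begins with $\ch S_\m$, so it is at least $\chi_\m$ on every word. It vanishes on words with two consecutive equal letters, since $e_i^2=0$ on exterior powers of $\V$. Hence $\chi_\m$ descends to $T$. For ladders with $|\m'|\le|\m|$ we have $\chi_\m(w_{\m'})=\delta_{\m\m'}$, so these forms separate the points of $T$. Therefore $p(b_\m)=0$ for non-ladders, and the remaining $p(b_\m)$ form a basis of $T$ with nonnegative structure constants.

Now let $\m$ be a ladder. Expanding $e_\m$ in the basis and using induction on $|\m|$, we get
$$
w_\m=p(b_\m)+\sum_{|\m'|<|\m|}c_{\m'}w_{\m'},\qquad c_{\m'}\ge0.
$$
If some $c_{\m'}>0$, choose $g,h$ with $gw_\m h=0\ne gw_{\m'}h$. Multiplying the equation by $g$ and $h$ expresses zero as a nontrivial nonnegative combination of basis elements, which is impossible.
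\end{proof}

Let $p_d:U\to T^{\otimes d}$ be the iterated coproduct followed by $p^{\otimes d}$. It sends $e_i^{(k)}$ to the sum of all ways of placing $e_i$ in $k$ of the $d$ factors. The {\it support} of an element of $T^{\otimes d}$ is the set of tuples of diagrams occurring in it.

\begin{lemma}\label{lem:level}
The coefficient of $w_{\m_1}\otimes\cdots\otimes w_{\m_d}$ in $p_d(b_\m)$ is a nonnegative integer. It is $1$ if $\m=\sum_k\m_k$, and otherwise is zero unless $\m\succ\sum_k\m_k$. We have $p_d(b_\m)\ne0$ exactly when $\m$ is a sum of $d$ ladders, and these elements are linearly independent.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:TL}, the coefficient is that of $\chi_\m$ in $\chi_{\m_1}\cdots\chi_{\m_d}$. Lemma \ref{lem:product} gives the first two sentences. If the coefficient is nonzero, every word of $S_\m$ is a shuffle of $d$ words without consecutive equal letters, and Lemma \ref{lem:width} applies. Independence follows from triangularity.
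\end{proof}

Let $T_d^+$ be the $\N$-span of the $p_d(b_\m)$. By Theorem \ref{thm:U}, it is closed under multiplication and under $\sh$, and it contains $g^{\otimes d}$ for every diagram $g$.

\section{The Proof}

Put $\omega_n=e_1e_3\cdots e_{2n-1}\in T$. Identify $\sigma\in\NC_n$ with the diagram that has cups $\sigma$ and the same caps as $\omega_n$. Let $U_n\subset U$ be generated by $e_1,\ldots,e_{2n-1}$, and let
$$
W_{d,n}=p_d(U_n)\,\omega_n^{\otimes d}\ \subseteq\ W_{1,n}^{\otimes d}.
$$
The space $W_{1,n}$ has basis $\NC_n$. Linear maps between the spaces $W_{1,n}$, such as $\rho$, will act diagonally on tensor powers.

If $c_1<\cdots<c_n$ are the right endpoints of $\sigma$, its ladder is $\sum_r[2r-1,c_r-1]$. Indeed, the corresponding monomial is $\prod_r(e_{c_r-1}\cdots e_{2r})\cdot\omega_n$, and each letter applied to $\omega_n$ moves a right endpoint one step to the right. The letter $j$ occurs in this ladder $\lceil h_\sigma(0,j)/2\rceil$ times.

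The {\it fan of} a tuple $(\sigma_1,\ldots,\sigma_d)$ is obtained by sorting the $d$ heights at each position. The fan $\pi$ and the sum $\m(\pi)$ of the $d$ ladders determine each other, because both record the numbers
$$
n_{rj}=\#\{k: c_r(\sigma_k)>j\}=\#\{k:\lambda^j_k\ge j-2r+2\}\qquad(j\ge2r-1).
$$
Define $b_\pi=p_d(b_{\m(\pi)})$. Write $\pi'\unlhd\pi$ if every partial sum $\lambda_1^j+\cdots+\lambda_k^j$ for $\pi'$ is at most the corresponding sum for $\pi$.

\begin{lemma}\label{lem:fans}
The $b_\pi$ form a basis of $W_{d,n}$, and their $\N$-span is $T_d^+\cap W_{1,n}^{\otimes d}$. Every tuple with fan $\pi$ has coefficient $1$ in $b_\pi$. Every tuple in the support of $b_\pi$ has fan $\unlhd\,\pi$.
\end{lemma}
\begin{proof}
The coefficient $1$ comes from Lemma \ref{lem:level}. Suppose a nonzero $p_d(b_\m)$ occurs in an element of $T_d^+\cap W_{1,n}^{\otimes d}$. There is no cancellation, so its support lies in $\NC_n^d$. That support contains a tuple whose ladders sum to $\m$, so $\m=\m(\pi)$ for some $\pi$. In particular, $W_{d,n}$ lies in the span of the $b_\pi$.

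Consider
$$
x_\pi=p_d\Big(\prod_{r=1}^n e_{2n-1}^{(n_{r,2n-1})}\cdots e_{2r}^{(n_{r,2r})}e_{2r-1}^{(d)}\Big).
$$
It lies in $T_d^+$, and it lies in $W_{d,n}$ because each $e_{2r-1}^{(d)}$ commutes with everything to its right. It is a sum over the ways of handing the letter in position $(r,j)$ to $n_{rj}$ of the $d$ factors. Every tuple with fan $\pi$ arises in this way. Any $k$ factors together receive the letter $j$ at most
$$
\sum_r\min(n_{rj},k)=\lceil\lambda^j_1/2\rceil+\cdots+\lceil\lambda^j_k/2\rceil
$$
times. Reducing a word to normal form in $T$ can only delete letters, and all heights at $j$ have the same parity. So every tuple in the support of $x_\pi$ has fan $\unlhd\,\pi$.

Thus the $x_\pi$ are independent, and the $b_\pi$ are a basis of $W_{d,n}$. Moreover $x_\pi$ involves only those $b_{\pi'}$ with $\pi'\unlhd\pi$. An invertible triangular matrix has nonzero diagonal, so $x_\pi$ involves $b_\pi$. Hence its support contains that of $b_\pi$.
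\end{proof}

Let $\iota:\NC_n\to\NC_{n+1}$ add the arc $(2n+1,2n+2)$. It also acts on fans.

\begin{lemma}\label{lem:rotate}
We have $\iota b_\pi=b_{\iota\pi}$, and $\rho$ permutes the $b_\pi$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:fans}, an element of $T_d^+$ supported in $\iota(\NC_n)^d$ is an $\N$-combination of the $b_{\iota\pi'}$. Put $j=2n+1$. The element $\iota b_\pi=p_d(b_{\m(\pi)}e_j^{(d)})$ is of this kind. By Lemma \ref{lem:product} and positivity of the product in $U$, the coefficient of $b_{\iota\pi'}$ in it is
$$
\chi_{\m(\pi')+d[j,j]}\big(b_{\m(\pi)}e_j^{(d)}\big)\ \le\ \big(\chi_{\m(\pi')}\chi_{[j,j]}^{\,d}\big)\big(b_{\m(\pi)}e_j^{(d)}\big).
$$
Now $b_{\m(\pi)}\in U_n$. By Lemma \ref{lem:TL}, for $x\in U_n$ we have $\chi_{[j,j]}(xe_j^{(a)})=\delta_{a1}\varepsilon(x)$, where $\varepsilon$ is the counit. So the right side equals $\chi_{\m(\pi')}(b_{\m(\pi)})=\delta_{\pi\pi'}$. Since $\iota b_\pi\ne0$, the first assertion follows.

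For $\sigma\in\NC_n$, the cups of $\sh(\sigma)\,\omega_{n+1}$ are the shifted arcs of $\sigma$ and the arc $(1,2n+2)$. Joining $2n+1$ to $2n+2$ gives
$$
\iota\rho\sigma=e_{2n+1}\,\sh(\sigma)\,\omega_{n+1}.
$$
Hence $\iota\rho b_\pi\in T_d^+$, and $\rho b_\pi$ is an $\N$-combination of the $b_{\pi'}$. A nonnegative integer matrix of finite order is a permutation matrix.
\end{proof}

\begin{lemma}\label{lem:promotion}
We have $\rho^{-1}b_\pi=b_{\pro\pi}$.
\end{lemma}
\begin{proof}
Suppose $\sigma\in\NC_n$ matches $1$ with $q$. Then $h_\sigma(1,j)-h_\sigma(0,j)$ is $-1$ for $j<q$ and $1$ for $j\ge q$, and $h_\sigma(1,q-1)=0$. Comparing with \eqref{eq:local} gives $\rho^{-1}\sigma=\pro\sigma$.

For general $d$, we find a tuple with fan $\pi$ whose rotation has fan $\pro\pi$. We construct Dyck paths $f_1,\ldots,f_d$ and their individual promotions $g_1,\ldots,g_d$ one step at a time, so that for $0\le j<2n$ the multisets
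$$
\{(f_k(j+1),g_k(j))\}_k\quad\text{and}\quad\{(\lambda^{j+1}_k,\mu^j_k)\}_k
$$
agree, and the entries of each pair differ by $1$. For $j=0$ all pairs are $(1,0)$. To continue, extend the path currently at $(\lambda_k^j,\mu_k^{j-1})$ to height $\lambda_k^{j+1}$. Its new pair is
$$
\big(\lambda_k^{j+1},\ |\mu_k^{j-1}+\lambda_k^{j+1}-\lambda_k^j|\big),
$$
whose entries again differ by $1$. Distinct first entries differ by at least $2$, so the pairs can be listed with both entries weakly decreasing. By \eqref{eq:local}, the new multiset is the required one.

Write $\rho^{-1}b_\pi=b_{R\pi}$. Our tuple is in the support of $b_\pi$, so $\pro\pi\unlhd R\pi$ by Lemma \ref{lem:fans}. Both $\pro$ and $R$ are bijections of a finite poset, so they are equal.
\end{proof}

Let $h_\pi(i,j)$ be the maximum of $h_\sigma(i,j)$ over all entries $\sigma$ of all tuples in the support of $b_\pi$. By Lemmas \ref{lem:fans} and \ref{lem:promotion}, $h_\pi(i,i+j)$ is the height at $j$ of the top path of $\pro^i\pi$.

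\begin{lemma}\label{lem:matching}
There is a matching $\tau(\pi)\in P_n$ with $h_{\tau(\pi)}=h_\pi$.
\end{lemma}
\begin{proof}
Write $h=h_\pi$, and for $i<j<i+2n$ put
$$
D(i,j)=\tfrac12\big(h(i-1,j-1)+h(i,j)-h(i-1,j)-h(i,j-1)\big).
$$
This is an integer, since $h(i,j)\equiv j-i\pmod 2$. It is nonnegative, because \eqref{eq:local} gives $\mu_1^j\ge\mu_1^{j-1}+\lambda_1^{j+1}-\lambda_1^j$ for every fan. The identity $h(i,j)=h(j,i+2n)$ makes $D$ a symmetric matrix on $\Z/2n\Z$, with zero diagonal. Each row sum telescopes to $1$. So $D$ is the adjacency matrix of a matching $\tau$. The function $h_\tau$ has the same second differences as $h$, and the same values for $j=i$ and $j=i+1$. Hence $h_\tau=h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma$ be a cactus network with $\L(\Gamma)\ne0$. Then every component of its medial graph reaches the boundary. Sweep out the disk by growing circles, starting near a point of a strand. This obtains $\L(\Gamma)$ from the element of $\NC_1$ by a sequence of the following maps: the rotation $\rho$, the insertion $\iota$ of an arc, the capping $\iota^{-1}e_{2m-1}$ of the last two of $2m$ points, and the addition of a crossing, which is $1+te_1$ or $t+e_1$. On tensor powers, the last two are
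$$
\sum_at^ap_d(e_1^{(a)})\qquad\text{and}\qquad\sum_at^{d-a}p_d(e_1^{(a)}).
$$
By Lemmas \ref{lem:fans} and \ref{lem:rotate}, all these maps carry each $b_\pi$ to an $\N[t]$-combination of basis vectors. Therefore
\begin{equation}\label{eq:network}
\L(\Gamma)^{\otimes d}=\sum_\pi C_\pi(\Gamma)\,b_\pi,
\end{equation}
where the $C_\pi(\Gamma)$ are polynomials in the conductances with coefficients in $\N$.

Conversely, each vector $(1+t_1e_{i_1})\cdots(1+t_ke_{i_k})\omega_n$, with $t_r>0$ and $0<i_r<2n$, is of the form $\L(\Gamma)$. The $d$-th tensor powers of these vectors span $W_{d,n}$. So $W_{d,n}$ is the span of all the $\L(\Gamma)^{\otimes d}$, which is the dual space of $G_{d,n}$. Let $\{C_\pi\}$ be the basis dual to $\{b_\pi\}$.

Now (1) is Lemma \ref{lem:TL}, (2) is \eqref{eq:network}, and (4) is Lemma \ref{lem:promotion}. Multiplication in $G_n$ is dual to the inclusion $W_{d+d',n}\subseteq W_{d,n}\otimes W_{d',n}$, and $p_{d+d'}=(p_d\otimes p_{d'})\Delta$. By the independence in Lemma \ref{lem:level}, the coefficient of $C_{\pi''}$ in $C_\pi C_{\pi'}$ is that of $\chi_{\m(\pi'')}$ in $\chi_{\m(\pi)}\chi_{\m(\pi')}$. This proves (3).

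\medskip

We turn to (5). If $(\sigma_1,\ldots,\sigma_d)$ has fan $\pi$, then Lemmas \ref{lem:level} and \ref{lem:fans} give
\begin{equation}\label{eq:triangular}
L_{\sigma_1}\cdots L_{\sigma_d}\in C_\pi+\sum_{\pi'\rhd\pi,\ \m(\pi')\succ\m(\pi)}\N\,C_{\pi'}.
\end{equation}
For fixed $j$ and $a$, the fans with $\lambda_1^j>a$ form an upper set for $\unlhd$. So the ideal generated by the $L_\sigma$ with $h_\sigma(0,j)>a$ is spanned by the $C_\pi$ with $h_\pi(0,j)>a$. By rotation, the same holds for any pair $(i,j)$. Take $a=h_\tau(i,j)$, sum over all pairs, and use \eqref{eq:order} and Lemma \ref{lem:matching}. We obtain
\begin{equation}\label{eq:J}
J_\tau:=(L_\sigma:\sigma\not\le\tau)=\operatorname{span}\{C_\pi:\tau(\pi)\not\le\tau\}.
\end{equation}

Let $\sigma_0\in\NC_n$ be the Dyck path $h_\tau(0,\cdot)$. It is obtained from $\tau$ by repeatedly replacing a crossing pair of arcs by a nested pair, so $\sigma_0\le\tau$. Any path that rises above $\sigma_0$ somewhere has its grove coordinate in $J_\tau$. The fans whose top path is weakly above $\sigma_0$ form an upper set for $\unlhd$, so \eqref{eq:triangular} gives
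\begin{equation}\label{eq:hyperplane}
J_\tau+(L_{\sigma_0})=J_\tau+\operatorname{span}\{C_\pi:\text{the top path of $\pi$ is $\sigma_0$}\}.
\end{equation}

Clearly $J_\tau$ vanishes on $E_\tau$. For the converse we use Hodge's induction from standard monomial theory, first on $\tau$ and then on degree. Let $f$ be homogeneous of positive degree and vanish on $E_\tau$. It vanishes on $E_\eta$ for all $\eta<\tau$, so it lies in each $J_\eta$. By \eqref{eq:J}, modulo $J_\tau$ it involves only those $C_\pi$ with $\tau(\pi)=\tau$. These fans have top path $\sigma_0$, so $f\equiv L_{\sigma_0}f'$ by \eqref{eq:hyperplane}. Since $L_{\sigma_0}>0$ on $E_\tau$, the function $f'$ vanishes there. Hence $f'\in J_\tau$, and $f\in J_\tau$.

Thus $J_\tau$ is the ideal of $X_\tau$, and \eqref{eq:J} gives the vanishing and the basis in (5). Strict positivity follows from (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
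The first assertion has just been proved. For the Cohen--Macaulay property we degenerate $\C[X_\tau]$ to the Stanley--Reisner ring of a ball, as is done for positroid varieties in \cite{KLS}.

Regard a fan as a multichain of Dyck paths. The condition $\tau(\pi)\le\tau$ passes to sub-multichains, because $C_\pi$ occurs in $C_{\pi'}C_{\pi''}$ when $\pi$ is the union of $\pi'$ and $\pi''$, and \eqref{eq:J} is an ideal. Repeating every path $k$ times commutes with promotion, and so does not change $\tau(\pi)$. Hence $\tau(\pi)$ depends only on the underlying chain, and the chains with $\tau(\pi)\le\tau$ form a simplicial complex $\Sigma_\tau$.

Choose a term order on the variables $L_\sigma$ in which, in each degree, monomials with $\prec$-smaller multisegment are larger. Among monomials with the same fan, make the sorted one smallest, by breaking ties with the sum of the squares of the areas under the paths. By \eqref{eq:triangular}, every unsorted monomial is an initial term of the ideal of $X_\tau$. So is every sorted monomial with $\tau(\pi)\not\le\tau$. By the dimension count in Theorem \ref{thm:main}(5), the initial ideal is the Stanley--Reisner ideal of $\Sigma_\tau$.

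We claim that $\Sigma_\tau$ is a PL ball of dimension $c(\tau)$, with boundary $\Sigma'=\bigcup_{\eta<\tau}\Sigma_\eta$. See \cite[\S4.7]{OM} for the PL topology used. If $c(\tau)=0$ it is a point. Otherwise, by induction, the $\Sigma_\eta$ are the cells of a PL regular cell complex. So $\Sigma'$ is PL homeomorphic to the order complex of $\{\eta:\eta<\tau\}$. This is a PL sphere, since the interval $[\hat0,\tau]$ is thin \cite{Lam15} and shellable \cite{HK}.

Multiplication by $L_{\sigma_0}$ is injective on $\C[X_\tau]$. By \eqref{eq:hyperplane}, the $d$-fans on $\Sigma_\tau$ with top path $\sigma_0$ are therefore as numerous as the $(d-1)$-fans on $\Sigma_\tau$. Removing the top path is an injection from the first set to the second, hence a bijection. So $\Sigma_\tau$ is a cone with apex $\sigma_0$. Every face outside $\Sigma'$ contains $\sigma_0$, so the base of the cone is the deletion of the vertex $\sigma_0$ from the sphere $\Sigma'$. This deletion is a PL ball bounded by the link of $\sigma_0$, and the claim follows. By Reisner's criterion, $\C[X_\tau]$ is Cohen--Macaulay.

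\medskip

By Serre's criterion, it remains to show that $X_\tau$ is smooth in codimension one. We induct on $c=c(\tau)$. For $c\le1$ the ring $\C[X_\tau]$ is a polynomial ring, so let $c\ge2$. Call the $X_\eta$ with $\eta\lessdot\tau$ {\it facets}, and put
$$
I(\eta)=\{i\in\Z/2n\Z:h_\eta(i,\cdot)\ne h_\tau(i,\cdot)\}.
$$
By \eqref{eq:J}, the ideal \eqref{eq:hyperplane} is the intersection of the primes $J_\eta$ with $\eta<\tau$ and $0\in I(\eta)$. Rotating, we obtain for each $i$ a reduced hyperplane section $D_i$ of $X_\tau$. Being of pure codimension one, it is the union of the facets with $i\in I(\eta)$.

Suppose the cover $\eta\lessdot\tau$ replaces $(q_1,q_3),(q_2,q_4)$ by $(q_1,q_2),(q_3,q_4)$, with the four points in cyclic order. Then $I(\eta)$ is the union of the cyclic intervals $[q_2,q_3)$ and $[q_4,q_1)$. This set is nonempty and determines $\eta$. Consequently, if a point lies on exactly one or two facets, some $D_i$ coincides near that point with a single facet. If the point is smooth on its facets, it is therefore smooth on $X_\tau$.

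The singular locus of a facet has dimension at most $c-3$, by induction. By \eqref{eq:J}, three facets meet in the union of the $X_\zeta$ with $\zeta$ below all three, and thinness gives $c(\zeta)\le c-3$. Thus the singular locus of $X_\tau$ meets $D_0$ in dimension at most $c-3$. A component of dimension $c-1$ would meet this hyperplane section in dimension at least $c-2$, so there is none.
\end{proof}

We finish by comparing $X_\tau$ with the definition in \cite{Lam18}. There $E_n$ is embedded in $\operatorname{Gr}(n-1,2n)$, with coordinates indexed by the $2n$ gaps between the boundary points. The Pl\"ucker coordinate $\Delta_I$ is the sum of the $L_\sigma$ such that each region of $\sigma$ has exactly one gap outside $I$. The electroid variety is cut out by a positroid variety, whose ideal is generated by the $\Delta_I$ that vanish on $E_\tau$ \cite{KLS}. These lie in $J_\tau$, by positivity.

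Conversely, suppose $h_\sigma(i,j)>h_\tau(i,j)$. Read the circle starting from the point $i+1$, and let $I$ omit the last gap of each region of $\sigma$. Then $\Delta_I$ is $L_\sigma$ plus other coordinates $L_{\sigma'}$ with $h_{\sigma'}(i,\cdot)\ge h_\sigma(i,\cdot)$. These $\Delta_I$ vanish on $E_\tau$, and by triangularity they generate $J_\tau$. So the two definitions agree.

\end{document}
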